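\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{The Jensen--Varadhan formula characterizes\\ the log-gamma polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study right tail large deviations of the planar directed polymer with i.i.d.\ site weights. For log-gamma weights the rate function has the Jensen--Varadhan form: the cost of an antishock is its entropy production. We prove that, among weights with $2+\e$ moments and a small negative moment, no other distribution has this property. This remains true if the entropy is arbitrary and the formula is required only for arbitrarily weak antishocks near one slope. We also prove that for every other distribution, every stationary measure of the polymer has nonadditive large deviations at arbitrarily small tilts. The main tool is the real analyticity of the fractional moment Lyapunov exponents for general weights.
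\end{abstract}

\section{Introduction}

A directed polymer in a random environment gives each lattice path the product of the random weights that it visits. We consider up-right paths on $\Z^2$ and label the point $(x,t-x)$ by its level $t$ and its horizontal coordinate $x$. A path is then a sequence $\pi=(\pi_0,\dots,\pi_n)$ with $\pi_t-\pi_{t-1}\in\{0,1\}$. The weights $\{Y_{t,x}\}$ are i.i.d.\ copies of a positive random variable $Y$, and the \emph{point-to-point partition function} is
\begin{equation}
Z_{n,y}=\sum_{\pi:\ \pi_0=0,\ \pi_n=y}\ \prod_{t=1}^n Y_{t,\pi_t},\qquad 0\le y\le n .
\end{equation}
Throughout the paper we assume that
\begin{equation}\label{ass}
Y\text{ is not constant, and }\E\big(Y^{2+\e_0}+Y^{-\e_0}\big)<\infty\text{ for some }\e_0\in(0,1].
\end{equation}
This covers $Y=e^{\beta\omega}$ for Gaussian or bounded $\omega$ and every $\beta>0$. The \emph{free energy} and the \emph{right tail rate function} are
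\begin{equation}\label{pJ}
p(v)=\lim_{n\to\infty}\frac1n\E\log Z_{n,\fl{nv}},\qquad
J(r,v)=-\limsup_{n\to\infty}\frac1n\log\Pb\{\log Z_{n,\fl{nv}}\ge nr\}.
\end{equation}
The function $p$ is concave and continuous on $[0,1]$ \cite[Theorem 3.1]{GS}.

We call $Y$ \emph{inverse gamma} if $1/Y$ has a gamma distribution, with any shape and scale. This is the log-gamma polymer of \cite{Sep}, whose rate function was computed by Georgiou and Sepp\"al\"ainen \cite{GS}. For shape $\mu$ and scale $1$, their Theorem 2.2 and Remark 2.3 can be written as
\begin{equation}\label{GSf}
J(r,v)=\int_0^\mu\big(r+(1-v)\Psi_0(\theta)+v\Psi_0(\mu-\theta)\big)_+\,d\theta ,
\end{equation}
where $\Psi_0$ is the digamma function.

Formula \eqref{GSf} has an interpretation that makes sense for all weights. The polymer defines a growing interface through
\begin{equation}\label{dyn}
h(t,y)=\log Y_{t,y}+\log\big(e^{h(t-1,y)}+e^{h(t-1,y-1)}\big).
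\end{equation}
Its macroscopic equation is the conservation law $\partial_tu+\partial_yH(u)=0$ for the slope $u=-\partial_yh$, with the convex flux
\begin{equation}\label{H}
H(u)=\max_{0\le v\le1}\{p(v)+uv\}.
\end{equation}
A right tail deviation creates an antishock, that is, a jump of $u$ that the entropy condition forbids. For the totally asymmetric exclusion process, Jensen and Varadhan \cite{Jen,Var} found that the cost of an antishock is the rate at which it produces the entropy of the stationary measures. Formula \eqref{GSf} is of exactly this form.

It is natural to ask whether this is a general law. If it were, the upper tail of any polymer would be determined by the flux and one further function of one variable. A related question is whether the stationary measures of a general polymer have additive large deviations, as a one-dimensional equilibrium system with short range interactions does.

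We answer both questions under \eqref{ass}. Each property holds if and only if $Y$ is inverse gamma (Theorems \ref{main} and \ref{stat}). For all other weights the failure occurs arbitrarily close to the typical behavior. It occurs in every interval of slopes that contains an antishock, and for every stationary measure.

The proofs concern the \emph{moment Lyapunov exponent}
\begin{equation}\label{La}
\Lambda(\xi,\kappa)=\lim_{n\to\infty}\frac1n\log\sum_{y=0}^n e^{\kappa y}\,\E Z_{n,y}^\xi .
\end{equation}
Each property forces a small piece of the graph of $\Lambda$ to consist of differences of points on one curve in $\R^3$. We show that $\Lambda$ is real analytic, and use this to continue the curve until it reaches the coordinate directions and the integer moments $\xi=1,2$. There $\Lambda$ can be computed for all weights, and the resulting identities identify $Y$.

\medskip\noindent\emph{Earlier literature.}
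The Jensen--Varadhan large deviation principle for the totally asymmetric exclusion process was completed in \cite{QT}. Functionals of the same form arise from weakly asymmetric systems and from viscous stochastic conservation laws \cite{BD,Mar,BBMN}, and for the directed landscape \cite{DDV,DT}. Janjigian \cite{Jan} extended the computation of \cite{GS} to the O'Connell--Yor polymer. For last passage percolation without exact solvability, Agarwal \cite{Aga} proved a large deviation principle at the level of the metric.

The closest earlier work on our first question is by Barr\'e and Feliachi \cite{BF}. They analyze a mean-field run-and-tumble model at a formal level, and find that its antishock costs differ from the Jensen--Varadhan functional outside a small Mach number limit. We know of no earlier rigorous result of this kind for a lattice growth model.

Two characterizations of solvable polymers are known. Chaumont and Noack \cite{CN} classified models with a product-form stationarity property. Thiery and Le Doussal \cite{TL} derived the moments of the weights from solvability by the coordinate Bethe ansatz. The last step of our argument is related to their two-replica computation. Both works assume a microscopic algebraic structure, whereas our hypotheses involve only exponential rates. Stationary measures for general weights were constructed from Busemann functions in \cite{JR1,JR2}. Nonlocal large deviations in other nonequilibrium systems are reviewed in \cite{Der}. For moment Lyapunov exponents of polymers in higher dimensions see \cite{JL}.

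Several techniques are borrowed. Lemma \ref{strict} combines fractional moments and a change of measure, as in \cite{CV,Lac}, with the fact that a Lipschitz graph is nearly straight at most scales \cite{Jon}. Proposition \ref{anal} adapts the transfer operator method for products of random matrices \cite{LeP,Hen} to infinite matrices. Lemma \ref{BK} is a convex order substitute for the van den Berg--Kesten inequality. Convex comparison of polymers is used in \cite{Junk}, and inequalities of van den Berg--Kesten type for solvable polymers are proved in \cite{GHZ}.

\medskip\noindent\emph{Notation.}
We write $\varphi(\xi)=\E Y^\xi$, $M=\log\varphi$, $x_+=\max(x,0)$ and $\|X\|_q=(\E|X|^q)^{1/q}$ for $q>0$. We also set
\[
F_u(\xi)=\Lambda(\xi,u\xi)/\xi .
\]
Constants $c,C\in(0,\infty)$ may change from line to line. We use two classical facts. A power series with nonnegative coefficients is singular at the positive point of its circle of convergence (Pringsheim). A finite endpoint of the interval on which $\varphi$ is finite is a singular point of $\varphi$ (Landau); see \cite[Chapter II, \S5]{Wid}.

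\section{Rigidity of the large deviations}

\subsection{The polymer with i.i.d.\ weights}

An \emph{antishock} is a pair $u_-<u_+$ such that $H$ is not affine on $[u_-,u_+]$. Its velocity $v$ and growth rate $r$ are defined by the chord
\[
H(u_\pm)=r+u_\pm v .
\]
All slopes of $H$ lie in $[0,1]$, so $0<v<1$. An \emph{entropy} on an open interval $U$ is a convex function on $U$. Only its second derivative matters, and this is a locally finite measure $m$. We say that the \emph{Jensen--Varadhan formula holds on $U$} if there is such a measure $m$ for which
\begin{equation}\label{JV}
J(r,v)=\int_{(u_-,u_+)}\big(r+uv-H(u)\big)\,m(du)\quad\text{for every antishock with }u_\pm\in U.
\end{equation}
For a smooth entropy $S$ with flux $q'=S'H'$, the right side equals $[q]-v[S]$, the entropy produced by the jump per unit time. No regularity of $H$ or $m$ is assumed.

\begin{theorem}\label{main}
Assume \eqref{ass}. The following are equivalent.
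\begin{itemize}
\item[(a)] The Jensen--Varadhan formula holds on some open interval on which $H$ is not affine.
\item[(b)] The Jensen--Varadhan formula holds on $\R$.
\item[(c)] $Y$ is inverse gamma.
\end{itemize}
\end{theorem}

\begin{remark}
The theorem concerns exact equality. It is compatible with agreement to leading order as $u_+-u_-\to0$, which is what KPZ universality predicts. We do not estimate the size of the discrepancy. We also leave open whether the moment $2+\e_0$ in \eqref{ass} can be replaced by an arbitrarily small one.
\end{remark}

The passage from the local statement (a) to the global statement (c) rests on the following regularity theorem.

\begin{theorem}\label{reg}
Assume \eqref{ass}. Then $\Lambda$ is real analytic in a neighborhood of $(0,2]\times\R$ and strictly convex on $(0,2]\times\R$. The set $O=\nabla\Lambda((0,2)\times\R)$ is open. If $(r,v)=\nabla\Lambda(\xi,\kappa)\in O$, then the upper limit in \eqref{pJ} is a limit, and
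\begin{equation}\label{Leg}
J(r,v)=\xi r+\kappa v-\Lambda(\xi,\kappa),\qquad \nabla J(r,v)=(\xi,\kappa).
\end{equation}
Every $u_0\in\R$ has a neighborhood in which all antishocks satisfy $(r,v)\in O$.
\end{theorem}

\begin{remark}
For an antishock with $(r,v)\in O$, the number $J(r,v)$ is its cost in the following sense. Start \eqref{dyn} from $h(0,y)=\min(-u_-y,-u_+y)$. Then
\[
\Pb\{h(n,\fl{nv})\ge nr\}=e^{-nJ(r,v)+o(n)}.
\]
The lower bound follows from $h(n,y)\ge\log Z_{n,y}$. For the upper bound, Lemma \ref{roots} gives $\kappa/\xi\in(u_-,u_+)$, so $\xi h(0,y)\le-\kappa y$. Chebyshev's inequality with exponent $\xi$ then applies.
\end{remark}

\subsection{The stationary polymer}

Let $h(0,\cdot)$ be a random function on $\Z$ that is independent of the weights on levels $t\ge1$, and let $h$ evolve by \eqref{dyn}. Set
\[
B(y,y')=h(0,y)-h(0,y'),\qquad X_y=B(y-1,y).
\]
The law of $(X_y)$ is a \emph{stationary measure} if it is shift invariant and the increments of $h(t,\cdot)$ have this same law for every $t\ge0$.

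We say that a stationary measure is \emph{additive near its mean} if there are $\e>0$ and a function $k:(-\e,\e)\to\R$ with the following property. For any fixed $\theta_1,\dots,\theta_l\in(-\e,\e)$,
\begin{equation}\label{add}
\log\E\exp\sum_{i=1}^l\theta_iB(y_{i-1},y_i)=\sum_{i=1}^l(y_i-y_{i-1})\,k(\theta_i)+o(y_l-y_0),
\end{equation}
uniformly over integers $y_0\le\dots\le y_l$ as $y_l-y_0\to\infty$. In words, disjoint long intervals are independent on the exponential scale, at least for small tilts.

\begin{theorem}\label{stat}
Assume \eqref{ass}. There is a stationary measure that is additive near its mean if and only if $Y$ is inverse gamma.
\end{theorem}

\begin{corollary}\label{cor}
Assume \eqref{ass} and that $Y$ is not inverse gamma. Then no stationary measure has either of the following properties.
\begin{itemize}
\item[(i)] $X_0$ has all moments, and for some $C$ the joint cumulants satisfy
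\[
\sum_{y_2,\dots,y_j\in\Z}|\operatorname{cum}(X_0,X_{y_2},\dots,X_{y_j})|\le C^jj!\qquad\text{for all }j\ge1 .
\]
\item[(ii)] $\E e^{\e|X_0|}<\infty$ for some $\e>0$, and for some $C$,
\[
C^{-1}\Pb(A)\Pb(A')\le\Pb(A\cap A')\le C\,\Pb(A)\Pb(A')
\]
for all $A\in\sigma(X_y:y\le0)$ and $A'\in\sigma(X_y:y\ge1)$.
\end{itemize}
\end{corollary}

Property (i) is the usual output of a convergent cluster expansion, and (ii) is typical of one-dimensional Gibbs measures with bounded short range interactions. Thus the stationary measures of the Gaussian polymer have neither property, however high the temperature.

\section{The Lyapunov exponent for general weights}

This section proves Theorem \ref{reg}. We begin with some standard bounds.

\begin{lemma}\label{basic}
The limit \eqref{La} exists and is finite and convex for $0<\xi\le2+\e_0$, $\kappa\in\R$. Moreover:
\begin{itemize}
\item[(a)] $\E\max_ye^{\kappa y}Z_{n,y}^\xi$ is at most $e^{n\Lambda(\xi,\kappa)}$ and equals $e^{n\Lambda(\xi,\kappa)+o(n)}$.
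\item[(b)] $\Lambda(\xi,\kappa)=\kappa+\Lambda(\xi,-\kappa)$, and for $\xi\le2$,
\begin{equation}\label{axis}
0\le\Lambda(\xi,\kappa)-M(\xi)-\kappa_+\le2\log\big(1+e^{-|\kappa|/2}\big).
\end{equation}
\item[(c)] There are $\xi_1>0$ and $C$ such that
\begin{equation}\label{conc}
\E Z_{n,y}^\xi\le\exp\big(\xi\,\E\log Z_{n,y}+C\xi^2n\big)\quad\text{for }|\xi|\le\xi_1 .
\end{equation}
Also $F_u(\xi)\ge H(u)$, and $F_u(\xi)\le H(u)+C\xi$ for $0<\xi\le\xi_1$ and all $u$.
\end{itemize}
\end{lemma}

\begin{proof}
The expectation in (a) is supermultiplicative, as one sees by restarting the paths from the maximizing point. It differs from the sum in \eqref{La} by a factor of at most $n+1$. This gives (a) and the existence of the limit. Convexity follows from H\"older's inequality, and finiteness from
\[
\E Z_{n,y}^\xi\le\binom ny^{\max(\xi,1)}\varphi(\xi)^n .
\]
This bound, the inequality $\sum_y\binom ny^2e^{\kappa y}\le(1+e^{\kappa/2})^{2n}$ and the term $y=0$ give \eqref{axis} for $\kappa\le0$. Exchanging the two axes gives the rest of (b).

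The proof of \eqref{conc} is the usual martingale argument \cite{CSY,LW}. Let $\hat Z$ be $Z=Z_{n,y}$ with the weights on level $t$ replaced by $1$. Then $Z/\hat Z$ is a convex combination of those weights, with coefficients independent of them. By Jensen's inequality, $(Z/\hat Z)^{\pm\e_0}$ has bounded conditional expectation given the other levels. Hence the increments $\Delta_t$ of the Doob martingale of $\log Z$ along the levels satisfy $\E_{t-1}e^{\e_0|\Delta_t|}\le C$. So $\E_{t-1}e^{\xi\Delta_t}\le e^{C\xi^2}$ for $|\xi|\le\e_0/2$, which proves \eqref{conc}.

Superadditivity gives $\E\log Z_{n,y}\le np(y/n)$, and the upper bound on $F_u$ follows. The lower bound is Jensen's inequality.
\end{proof}

\begin{lemma}\label{strict}
For $u\in\R$ and $0<s<\xi\le2$ we have $F_u(s)<F_u(\xi)$. In particular $F_u(\xi)>H(u)$.
\end{lemma}

\begin{proof}
For a set $\cP$ of $n$-step paths from $0$, let $Z(\cP)=\sum_{\pi\in\cP}e^{u\pi_n}\prod_tY_{t,\pi_t}$. Let $Z$ be the sum over all paths. Then $\|Z\|_\xi=e^{nF_u(\xi)+o(n)}$, and similarly for $s$.

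\emph{Step 1: a gain in a corridor.} Choose $y_0$ with $0<\Pb\{Y>y_0\}<1$, and put $\chi=\mathbf 1\{Y>y_0\}-\Pb\{Y>y_0\}$. The ratio
\[
\operatorname{Cov}\big(\chi,(a+Y)^s\big)\big/\E\big[Y(a+Y)^{s-1}\big]
\]
is positive and continuous in $a\in[0,\infty)$. It tends to $s\operatorname{Cov}(\chi,Y)/\E Y>0$ as $a\to\infty$, so it is bounded below. For $0\le t\le1$, the $t$-derivative of $(a+e^tY)^s$ is at most $CY(a+Y)^{s-1}$. Hence there is $c>0$ such that
\begin{equation}\label{onesite}
\E\big[(1+\delta\chi)(a+Y)^s\big]\ge\E(a+e^{c\delta}Y)^s\qquad(a\ge0,\ 0\le\delta\le1).
\end{equation}

Let $w\ge1$. Suppose that every path in $\cP$ visits at least $n/2$ sites of a set $D$ with $|D|\le7wn$. Since $Z(\cP)$ is affine in each weight, we can apply \eqref{onesite} at the sites of $D$ one at a time. Together with H\"older's inequality and $\E\chi=0$, this gives
\[
e^{sc\delta n/2}\,\E Z(\cP)^s\le\E\Big[Z(\cP)^s\prod_{x\in D}(1+\delta\chi_x)\Big]\le e^{C\delta^2|D|}\,\|Z\|_\xi^s .
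\]
Take $\delta$ to be a small multiple of $1/w$. We obtain $c_1>0$, independent of $w$ and $n$, such that
\begin{equation}\label{corr}
\E Z(\cP)^s\le e^{-c_1n/w}\|Z\|_\xi^s .
\end{equation}

\emph{Step 2: few corridors suffice.} Let $L\ge2$ be an integer, $K=2L^2$, and $n$ a multiple of $L^K$. For a path $\pi$ and $0\le j\le K$, put
\[
\mathcal E_j=L^{-j}\sum_i\big(\pi_{iL^j}-\pi_{(i-1)L^j}\big)^2 .
\]
These numbers lie in $[0,n]$ and decrease with $j$. So $\mathcal E_j-\mathcal E_{j+1}\le n/K$ for some $j<K$. Take the first such $j$, set $w=L^j$, and cut time into blocks of length $Lw$.

In a given block, let $\Delta_1,\dots,\Delta_L$ be the increments of $\pi$ over the subblocks of length $w$, and let $\bar\Delta$ be their average. The block contributes $w^{-1}\sum_i(\Delta_i-\bar\Delta)^2$ to $\mathcal E_j-\mathcal E_{j+1}$. Call the block good if this is at most $w/L$. By the choice of $K$, at least half of the blocks are good. In a good block $\sum_i|\Delta_i-\bar\Delta|\le w$, so the path stays within $2w$ of its chord.

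Classify the paths by $j$, the set of good blocks, and the integers $\fl{\pi_{iLw}/w}$. For each $j$ there are at most $N_j=(2L+2)^{n/(Lw)}$ classes. For a given class, let $D$ consist of the sites in good blocks that are within $3w$ of the chord between the rounded endpoints. Then \eqref{corr} applies. The sum $Z_j$ over all classes with index $j$ therefore satisfies
\[
\E Z_j^s\le N_j^{s+1}e^{-c_1n/w}\|Z\|_\xi^s .
\]
Fix $L$ so large that $(s+1)L^{-1}\log(2L+2)\le c_1/2$. Then
\[
\E Z^s\le K^{s+1}\exp\big(-\tfrac12c_1L^{-K}n\big)\|Z\|_\xi^s ,
\]
which proves the lemma.
\end{proof}

\begin{lemma}\label{BK}
Let $Z$ and $Z'$ be point-to-point partition functions. Let $Z^{(2)}$ be the part of the product $ZZ'$ that comes from pairs of paths with no common vertex. Then $\E(Z^{(2)})^s\le\E Z^s\,\E(Z')^s$ for $0<s\le1$.
\end{lemma}

\begin{proof}
Replace the weights seen by the second path by independent copies, one site at a time. No pair uses a site twice. So, given all other weights, one replacement turns $a+(b+b')Y$ into $a+bY+b'Y'$, where $a,b,b'\ge0$. The new expression is a convex combination of $a+(b+b')Y$ and $a+(b+b')Y'$. By concavity, the $s$th moment does not decrease. When all sites have been replaced, drop the disjointness constraint.
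\end{proof}

\begin{proposition}\label{anal}
$\Lambda$ is real analytic near every point $(\xi_0,\kappa_0)$ with $0<\xi_0\le2$.
\end{proposition}

\begin{proof}
Put $s=\xi_0/2\le1$, $u=\kappa_0/\xi_0$ and $F=F_u(2s)$. By Lemma \ref{strict}, $\zeta=s(F_u(2s)-F_u(s))$ is positive. Set $\eta=\zeta/4$.

Let $A_n(x,z)$ be $e^{-nF+u(z-x)}$ times the partition function from $(0,x)$ to $(n,z)$. Let $\cX$ be the set of nonzero, finitely supported functions $f:\Z\to[0,\infty)$. Put $A_nf(z)=\sum_xf(x)A_n(x,z)$. The operator $A_n$ is a product of $n$ i.i.d.\ copies of $A_1$. By Lemma \ref{basic}(a),
\begin{equation}\label{an}
a_n:=\E\max_zA_n(0,z)^{2s}\le1,\qquad a_n^{1/n}\to1,\qquad\E\max_zA_n(0,z)^s\le e^{-\zeta n}.
\end{equation}
The variables $U_\pm(x)=\sum_zA_n(x,z)^se^{\pm\eta(z-x)}$ have laws that do not depend on $x$, and
\[
\E U_+\,\E U_-\le\rho_n:=(n+1)^2e^{2(\eta-\zeta)n},\qquad
\|U_+\|_2\|U_-\|_2\le\beta_n:=(n+1)^2e^{2\eta n}.
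\]
Note that $\rho_n\le\beta_n$, $\rho_n\to0$ and $\rho_n\beta_n\to0$.

\medskip\emph{Step 1: contraction and distortion.} For $f,f'\in\cX$ define
\begin{gather*}
N_\pm(f)=\sum_xf(x)^se^{\pm\eta x},\qquad N=N_+N_-,\\
D(f,f')=\sum_{x,y}|f(x)f'(y)-f(y)f'(x)|^se^{\eta(x-y)},\qquad
d(f,f')=\frac{D(f,f')}{\sqrt{N(f)N(f')}} .
\end{gather*}
We use $|\sum b_i|^s\le\sum|b_i|^s$ without further comment.

For $x<y$ and $z<w$, the minor $A_n(x,z)A_n(y,w)-A_n(x,w)A_n(y,z)$ is the total weight of the disjoint pairs of paths $x\to z$, $y\to w$. Indeed, intersecting pairs cancel when their tails are exchanged. By Lemma \ref{BK}, the $s$th moment of the minor is at most $\E A_n(x,z)^s\,\E A_n(y,w)^s$. The Cauchy--Binet formula now gives
\begin{equation}\label{contr}
\E D(A_nf,A_nf')\le\rho_nD(f,f').
\end{equation}

Define the probability vectors $\nu_\pm(x)=f(x)^se^{\pm\eta x}/N_\pm(f)$ and the growth factors $G_\pm=N_\pm(A_nf)/N_\pm(f)$. A prime denotes the same object for $f'$. Since $G_\pm\le\sum_x\nu_\pm(x)U_\pm(x)$, we have $\|G_\pm\|_q\le\|U_\pm\|_q$ for $q\ge1$. We claim that
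\begin{equation}\label{dist}
\|G_\pm-G'_\pm\|_q\le2\|U_\pm\|_q\,d(f,f'),\qquad\sum_x|\nu_\pm(x)-\nu'_\pm(x)|\le2d(f,f').
\end{equation}
By symmetry it is enough to treat the sign $+$. Rescale so that $N(f)=N(f')=1$. Put $\lambda=N_+(f)N_-(f')$, so that $N_+(f')N_-(f)=1/\lambda$. After exchanging $f$ and $f'$ if necessary, $\lambda\ge1$. Expanding the products gives
\begin{gather*}
\lambda-\lambda^{-1}\le d(f,f'),\qquad\sum_x|\lambda\nu_+(x)-\lambda^{-1}\nu'_+(x)|\le d(f,f'),\\
|\lambda G_+-\lambda^{-1}G'_+|\le\sum_{x,y}U_+(x)\,|f(x)f'(y)-f(y)f'(x)|^se^{\eta(x-y)}.
\end{gather*}
Now \eqref{dist} follows from Minkowski's inequality and
\[
|G_+-G_+'|\le|\lambda G_+-\lambda^{-1}G'_+|+(\lambda-\lambda^{-1})G'_+ ,
\]
together with the same inequality for $\nu_+$.

\medskip\emph{Step 2: the transfer operators.} Let $\cB$ be the Banach space of complex functions $\Phi$ on $\cX$ that are invariant under translation and scaling of $f$ and have finite norm $\|\Phi\|=\|\Phi\|_\infty+[\Phi]$. Here $[\Phi]$ is the least constant with $|\Phi(f)-\Phi(f')|\le[\Phi]\,d(f,f')$ for all $f,f'$. For $\alpha=(\alpha_+,\alpha_-)\in\mathbb C^2$ near $(1,1)$, define $\cL_\alpha$ by the case $n=1$ of
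\[
\cL_\alpha^n\Phi(f)=\E\big[W\,\Phi(A_nf)\big],\qquad W=G_+^{\alpha_+}G_-^{\alpha_-}.
\]
The formula then holds for all $n$. Write $\cL=\cL_{(1,1)}$. Our basic estimate is
\begin{multline}\label{split}
|W\Phi(A_nf)-W'\Phi(A_nf')|\\
\le|W-W'|\,\|\Phi\|_\infty+[\Phi]\,\sqrt{\frac{|WW'|}{G_+G_-G'_+G'_-}}\ \frac{D(A_nf,A_nf')}{\sqrt{N(f)N(f')}} .
\end{multline}
It holds because $\min(|W|,|W'|)\le|WW'|^{1/2}$. For $\alpha=(1,1)$ the large square root equals $1$. So \eqref{contr} and \eqref{dist} give
\begin{equation}\label{DF}
\|\cL^n\Phi\|_\infty\le\beta_n\|\Phi\|_\infty,\qquad[\cL^n\Phi]\le\rho_n[\Phi]+4\beta_n\|\Phi\|_\infty .
\end{equation}

Next take $n=1$, $q=1+\e_0/2$ and $|\alpha_\pm-1|\le\tau$. Then $U_\pm\in L^{2q}$. Since $G_\pm\ge c\sum_x\nu_\pm(x)Y_{1,x}^s$, Jensen's inequality bounds $\E G_\pm^{-\e_0}$ uniformly in $f$. Let $\Gamma$ be the product of $\max(G,1/G)^\tau$ over the four variables $G\in\{G_\pm,G'_\pm\}$. For small $\tau$, $\Gamma$ is bounded in $L^{q/(q-1)}$, uniformly in $f$ and $f'$. The large square root in \eqref{split} is at most $\Gamma$, and
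\begin{gather*}
|W|\le\Gamma G_+G_-,\qquad|W-W'|\le2\Gamma\big(|G_+-G_+'|\,G_-+G'_+|G_--G'_-|\big),\\
\|D(A_1f,A_1f')\|_q\le\|U_+\|_{2q}\|U_-\|_{2q}\,D(f,f').
\end{gather*}
By H\"older's inequality and \eqref{dist}, the operators $\cL_\alpha$ are uniformly bounded on $\cB$. Each function $\alpha\mapsto\cL_\alpha\Phi(f)$ is holomorphic. Cauchy's formula then shows that $\alpha\mapsto\cL_\alpha$ is holomorphic in operator norm.

\medskip\emph{Step 3: the essential spectrum.} For an integer $\ell\ge1$ put
\[
T_\ell(f)=\sum_{|x-y|>\ell}f(x)^sf(y)^se^{\eta(x-y)},\qquad S(f)=\max_xf(x)^{2s}.
\]
If $|z-w|>\ell$, then $A_\ell(x,z)$ and $A_\ell(y,w)$ depend on disjoint sets of weights. Hence
\begin{equation}\label{far}
\E T_\ell(A_\ell f)\le\rho_\ell N(f).
\end{equation}
Choose $R\ge\ell$ with $2(2\ell+1)e^{\eta(\ell-R)}\le1$. Let $x_0$ be a maximum point of $f$, and let $\bar f$ be the restriction of $f$ to $[x_0-R,x_0+R]$. Then
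\begin{equation}\label{trunc}
D(f,\bar f)\le N(f)-N(\bar f)\le2T_\ell(f),\qquad N(f)\le2T_\ell(f)+C_\ell S(f).
\end{equation}
To check the second inequality, consider the pairs $(x,y)$ in $N(f)$ with at least one point outside the window. Those with $|x-y|>\ell$ contribute at most $T_\ell(f)$. The others contribute at most
\[
2(2\ell+1)e^{\eta\ell}f(x_0)^s\sum_{|x-x_0|>R}f(x)^s\le\sum_{|x-x_0|>R}f(x_0)^sf(x)^se^{\eta|x-x_0|}\le T_\ell(f).
\]
The other two inequalities in \eqref{trunc} follow from the definitions.

The functions supported in $[-R,R]$ with maximum $1$ form a compact set on which $d$ is continuous. Choose a finite subset that approximates each of them within $\rho_\ell/\beta_\ell$ in $d$. Let $\cB_0$ be the closed subspace, of finite codimension, of those $\Phi$ that vanish on this subset. For $\Phi\in\cB_0$,
\[
|\Phi(f)|\le\|\Phi\|\big(\rho_\ell/\beta_\ell+4T_\ell(f)/N(f)\big).
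\]
If $N(\bar f)\ge N(f)/2$, this follows by comparing $f$ with $\bar f$ and using \eqref{trunc}. Otherwise $4T_\ell(f)\ge N(f)$ and the bound is trivial.

By \eqref{far} and \eqref{DF}, every $\Phi\in\cB_0$ satisfies $\|\cL^\ell\Phi\|_\infty\le5\rho_\ell\|\Phi\|$ and $[\cL^\ell\Phi]\le5\beta_\ell\|\Phi\|$. A second application of \eqref{DF} gives
\[
\|\cL^{2\ell}\Phi\|\le30\rho_\ell\beta_\ell\|\Phi\|\qquad(\Phi\in\cB_0).
\]
Fix $\ell$ with $30\rho_\ell\beta_\ell\le1/4$. For $\alpha$ near $(1,1)$, the operator $\cL_\alpha^{2\ell}$ has norm at most $1/2$ on $\cB_0$. So $z-\cL_\alpha$ is semi-Fredholm for $|z|>2^{-1/(2\ell)}$, and it is invertible for large $|z|$. In this region the spectrum of $\cL_\alpha$ therefore consists of isolated eigenvalues of finite multiplicity, and the resolvent is meromorphic \cite[Chapter IV, \S5]{Kato}.

\medskip\emph{Step 4: the eigenvalue $1$ is simple.} For a function $g$ on $\cX$ write $P^ng(f)=\E g(A_nf)$. Thus $N\cL^n\Phi=P^n(N\Phi)$. By Minkowski's inequality, \eqref{an} and the Cauchy--Schwarz inequality,
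\[
P^nS(f)\le a_n\Big(\sum_xf(x)^s\Big)^2\le N(f).
\]
From \eqref{far}, \eqref{trunc} and $\rho_\ell\le1/4$ we get
\begin{equation}\label{drift}
P^{n+\ell}N\le\tfrac12P^nN+C_\ell P^{n+\ell}S .
\end{equation}
Hence $\sup_n\|\cL^n1\|_\infty<\infty$, and then $\sup_n\|\cL^n\|<\infty$ by \eqref{DF}.

Let $\delta_0$ be the indicator of $0$. Then $\cL^n1(\delta_0)\ge a_n$. So \eqref{an} and Pringsheim's theorem show that $1$ is in the spectrum of $\cL$. Since the powers are bounded, the eigenvalue $1$ has no Jordan block, and the Ces\`aro averages of $\cL^n$ converge in norm to the projection $\Pi$ onto $\ker(\cL-1)$. Put $\Phi_0=\Pi1\ge0$. Every real $\Phi\in\ker(\cL-1)$ satisfies $|\Phi|\le\|\Phi\|_\infty\Phi_0$. In particular $\Phi_0\ne0$.

Let $\Phi\ge0$ be in $\ker(\cL-1)$, and put $g=N\Phi$, so that $Pg=g$. If $f\ge f'$, then $N(A_nf)\ge N(A_nf')$, and so
\[
g(A_nf)\ge N(A_nf')\Phi(A_nf)\ge g(A_nf')-[\Phi]\,D(A_nf,A_nf').
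\]
Take expectations and let $n\to\infty$. By \eqref{contr}, $g(f)\ge g(f')$. This monotonicity has two consequences.

First, $g\ge g(\delta_0)S$, and hence $g\ge g(\delta_0)P^nS$ for all $n$. Averaging \eqref{drift} over $n$ gives
\begin{equation}\label{harn}
\Phi\ge(2C_\ell)^{-1}\Phi(\delta_0)\,\Phi_0 .
\end{equation}
Second, if $\Phi(\delta_0)=0$, then $g(A_n\delta_0)=0$ almost surely. The function $A_n\delta_0$ is positive on $[0,n]$, so it dominates a positive multiple of any $f$ supported there. Therefore $\Phi=0$.

Now take any real $\Phi\in\ker(\cL-1)$, and let $t$ be the largest number with $\Phi\ge t\Phi_0$. By \eqref{harn} and maximality, $\Phi-t\Phi_0$ vanishes at $\delta_0$. So it vanishes everywhere, and $1$ is an algebraically simple eigenvalue.

\medskip\emph{Step 5: perturbation.} For $\alpha$ near $(1,1)$, the spectrum of $\cL_\alpha$ in a fixed small disc around $1$ is a single eigenvalue $\lambda(\alpha)$, which is holomorphic in $\alpha$ \cite[Chapter VII, \S1]{Kato}. For real $\alpha$ and $0\le\Phi\in\cB$ put
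\[
\gamma_\Phi(\alpha)=\limsup_{n\to\infty}n^{-1}\log\cL_\alpha^n\Phi(\delta_0).
\]
This function is convex and bounded above near $(1,1)$. If it vanishes at $(1,1)$, then it is continuous there. In that case $e^{\gamma_\Phi(\alpha)}$ is close to $1$, and by Pringsheim's theorem it is a pole of the resolvent. So it equals $\lambda(\alpha)$.

We apply this to $\Phi=1$ and to $\Phi=\Phi_*^4$, where $\Phi_*=\sum_x\nu_+(x)\nu_-(x)$. The function $\Phi_*$ lies in $\cB$ by \eqref{dist}. Both rates vanish at $(1,1)$. Indeed, the powers of $\cL$ are bounded, $\cL^n\Phi_*(\delta_0)\ge a_n$, and $\cL^n(\Phi_*^4)\ge(\cL^n\Phi_*)^4/(\cL^n1)^3$ by Jensen's inequality.

Since $\Phi_*\le\max_x(\nu_+\nu_-)^{1/2}$, for $0\le\alpha_\pm\le2$ we have
\[
\Phi_*^4\le\max_x\nu_+(x)^{\alpha_+}\nu_-(x)^{\alpha_-}\le1 .
\]
Evaluate this at $f=A_n\delta_0$, multiply by $N_+(f)^{\alpha_+}N_-(f)^{\alpha_-}$, and take expectations. The middle term becomes $e^{-n\xi F}\,\E\max_xe^{\kappa x}Z_{n,x}^\xi$, where
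\[
\xi=s(\alpha_++\alpha_-),\qquad\kappa=u\xi+\eta(\alpha_+-\alpha_-).
\]
The outer terms both have growth rate $\log\lambda(\alpha)$. Hence $\Lambda(\xi,\kappa)=\xi F+\log\lambda(\alpha)$. The map $\alpha\mapsto(\xi,\kappa)$ is a linear bijection that sends $(1,1)$ to $(\xi_0,\kappa_0)$, so the proof is complete.
\end{proof}

\begin{lemma}\label{roots}
$\Lambda$ is strictly convex on $(0,2]\times\R$. Let $Q=(\xi,\kappa)$ be a point of this strip and $(r,v)=\nabla\Lambda(Q)$. Then $0<v<1$, and the equation $H(u)=r+uv$ has exactly two roots $u_\pm(Q)$. They depend continuously on $Q$, and $u_-(Q)<\kappa/\xi<u_+(Q)$.
\end{lemma}

\begin{proof}
If $\Lambda$ is affine on a segment, then by analyticity it is affine on the part of the whole line that lies in the strip. By \eqref{axis}, this cannot be a line $\xi=\mathrm{const}$. So $\Lambda$ is strictly convex in $\kappa$, and \eqref{axis} gives $0<v<1$.

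Put $\bar u=\kappa/\xi$ and $j=\xi r+\kappa v-\Lambda(Q)$. Convexity gives
\[
F_{\bar u}(\xi')\ge r+\bar uv-j/\xi'\qquad(0<\xi'\le\xi),
\]
with equality at $\xi'=\xi$. Lemma \ref{strict} therefore forces $j>0$.

Suppose that $\Lambda$ is affine on a line through $Q$ that meets $\{\xi=0\}$ at $(0,\kappa_1)$. On this line $\Lambda$ agrees with its tangent plane at $Q$. So it tends to $\kappa_1v-j<(\kappa_1)_+$ at that point, contrary to \eqref{axis}. This proves strict convexity.

Finally, $r+\bar uv=F_{\bar u}(\xi)+j/\xi>H(\bar u)$. The convex function $H(u)-uv$ tends to $+\infty$ as $u\to\pm\infty$, because $0<v<1$. The assertions about the roots follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Analyticity and strict convexity have been proved. The map $\nabla\Lambda$ is continuous and injective on $(0,2)\times\R$, so it is a homeomorphism onto the open set $O$. The Legendre transform $\Lambda^*(r,v)=\xi r+\kappa v-\Lambda(\xi,\kappa)$ is therefore $C^1$ on $O$, with gradient $(\xi,\kappa)$. Chebyshev's inequality gives $J\ge\Lambda^*$ on $O$.

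For the opposite bound, give the pair consisting of $y$ and the environment the probability law proportional to $e^{\kappa y}Z_{n',y}^\xi\,d\Pb$. Since $\Lambda$ is differentiable, $(\log Z_{n',y},y)/n'$ converges to $(r,v)$ in probability under this law. So for $\e>0$ and large $n'$, there is $y'$ with $|y'-n'v|\le\e n'$ and
\[
\Pb\{\log Z_{n',y'}\ge n'(r-\e)\}\ge e^{-n'(\Lambda^*(r,v)+C\e)}.
\]
Take $n'=\fl{(1-C_1\e)n}$, where $C_1=C_1(v)$ is large enough that a path joins $(n',y')$ to $(n,\fl{nv})$. With probability at least $1/2$, and independently of $Z_{n',y'}$, the logarithmic weight of this path is at least $-C\e n$. Hence
\[
\liminf_{n\to\infty}n^{-1}\log\Pb\{\log Z_{n,\fl{nv}}\ge n(r-C\e)\}\ge-\Lambda^*(r,v)-C\e .
\]
Apply this with a slightly larger value of $r$, and use the continuity of $\Lambda^*$. This proves \eqref{Leg} and the existence of the limit.

For the last assertion, note that $F_u(2)-H(u)$ is positive and continuous. Choose an interval $U$ around $u_0$ whose length is less than $\inf_{u\in U}(F_u(2)-H(u))$. The chord of an antishock in $U$ exceeds $H$ by at most the length of $U$, and only on $(u_-,u_+)$. So $r+uv<F_u(2)$ for all $u\in\R$. Consider
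\[
\xi r+\kappa v-\Lambda(\xi,\kappa)=\xi\big(r+uv-F_u(\xi)\big),\qquad u=\kappa/\xi,\quad0<\xi\le2 .
\]
This function is negative if $\xi=2$ or $u\notin(u_-,u_+)$. By Lemma \ref{basic}(c), it tends to $0$ as $\xi\to0$, uniformly for $u\in[u_-,u_+]$. It is positive for fixed $u\in(u_-,u_+)$ and small $\xi$. So it has a maximum with $0<\xi<2$, and at that point $\nabla\Lambda=(r,v)$.
\end{proof}

\section{Proofs for the polymer with i.i.d.\ weights}

Theorems \ref{main} and \ref{stat} both reduce to the following statement.

\begin{proposition}\label{rigid}
Suppose that on a nonempty open interval $I$ there are a convex function $k$ and a function $g$ such that
\begin{equation}\label{R}
\Lambda\big(\theta'-\theta,\ k(\theta')-k(\theta)\big)=g(\theta')-g(\theta)\qquad(\theta,\theta'\in I,\ 0<\theta'-\theta\le2).
\end{equation}
Then $Y$ is inverse gamma.
\end{proposition}

\begin{proof}
Call $(I,k,g)$ a \emph{solution}, and write $Q(\theta,\theta')=(\theta'-\theta,k(\theta')-k(\theta))$. By Lemma \ref{basic}(b), the functions
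\begin{equation}\label{refl}
\theta\mapsto k(-\theta),\qquad\theta\mapsto k(-\theta)-g(-\theta)
\end{equation}
form a solution on $-I$. So each argument at one end of $I$ has a counterpart at the other end.

\medskip\emph{Step 1: the derivatives.} Let $\theta'-\theta\to0$ in \eqref{R}, keeping one of the two points fixed. By Lemma \ref{basic}(c), $g$ has one-sided derivatives $g'_\pm=H(k'_\pm)$. Now differentiate \eqref{R} from either side in $\theta$ and in $\theta'$. With $(r,v)=\nabla\Lambda(Q(\theta,\theta'))$, we find that $k'_\pm(\theta)$ and $k'_\pm(\theta')$ all solve $H(u)=r+uv$. The difference quotient of $k$ lies between the derivatives at $\theta$ and those at $\theta'$. Lemma \ref{roots} therefore shows that $k$ is differentiable and
\begin{equation}\label{upm}
k'(\theta)=u_-(Q(\theta,\theta')),\qquad k'(\theta')=u_+(Q(\theta,\theta')).
\end{equation}

\medskip\emph{Step 2: analytic continuation.} Let $\theta_*$ be a point of $I$, or a finite right endpoint of $I$ at which $k$ has a finite limit. Write $k_*$ for the value or limit of $k$ at $\theta_*$. Choose $\theta_1<\theta_2$ in $I\cap(\theta_*-2,\theta_*)$. For $\theta'\in I$ near $\theta_*$, the number $a=k(\theta')$ solves
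\begin{equation}\label{ift}
\Lambda(\theta'-\theta_1,a-k(\theta_1))-\Lambda(\theta'-\theta_2,a-k(\theta_2))=g(\theta_2)-g(\theta_1).
\end{equation}
Put $Q_i=(\theta_*-\theta_i,k_*-k(\theta_i))$ and $(r_i,v_i)=\nabla\Lambda(Q_i)$. At $(\theta_*,k_*)$, the $a$-derivative of the left side of \eqref{ift} is $v_1-v_2$.

By \eqref{upm} and continuity, $u_+(Q_1)=u_+(Q_2)$. So the two lines $u\mapsto r_i+uv_i$ have a common point. If $v_1=v_2$, then also $r_1=r_2$. This contradicts strict convexity, since $Q_1\ne Q_2$. The analytic implicit function theorem thus applies to \eqref{ift}. It shows that $k$ agrees with an analytic function near $\theta_*$, and by \eqref{R} so does $g$.

Hence every solution is analytic, and it extends analytically past any finite endpoint at which $k$ stays bounded. The extension is again a solution. Indeed, \eqref{R} persists by analytic continuation on the connected set of admissible pairs $(\theta,\theta')$. As in Step 1, $k'(\theta)$ and $k'(\theta')$ then belong to $\{u_-(Q),u_+(Q)\}$. These two roots are distinct and continuous, so \eqref{upm} persists and $k$ remains convex.

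We may therefore assume that the solution is maximal. Then $k\to+\infty$ at each finite endpoint of $I$.

\medskip\emph{Step 3: the endpoints.} Suppose that $I$ is unbounded above, and let $u_\infty=\lim_{\theta\to\infty}k'(\theta)$. If $u_\infty<\infty$, take $\theta'=\theta+1\to\infty$ in \eqref{R}. This gives $F_{u_\infty}(1)=H(u_\infty)$, contrary to Lemma \ref{strict}. If $u_\infty=\infty$, then \eqref{R} and \eqref{axis} give
\[
(g-k)(\theta+\xi)-(g-k)(\theta)\to M(\xi)\qquad(0<\xi\le2).
\]
So $M(2)=2M(1)$, which is impossible because $Y$ is not constant. By this and \eqref{refl}, $I$ is bounded. After a translation, $I=(0,b)$.

Let $\theta\downarrow0$ in \eqref{R}, with $\theta'<\min(b,2)$ fixed. Since $k(\theta)\to\infty$, \eqref{axis} shows that $g(0+)$ exists and is finite, and that $g(\theta')-g(0+)=M(\theta')$. Normalize $g(0+)=0$. The function $g$ is analytic on $(0,b)$. So Landau's theorem shows that $\varphi$ is finite there, and
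\begin{equation}\label{gM}
g=M\quad\text{on }(0,b).
\end{equation}
By \eqref{refl}, $g-k$ has a finite limit at $b$. Therefore $M(\theta)\to\infty$ as $\theta\uparrow b$. Assumption \eqref{ass} now gives $b>2$.

\medskip\emph{Step 4: the first two moments.} We have $\Lambda(1,\kappa)=M(1)+\log(1+e^\kappa)$. Put
\[
x(\theta)=\frac{\varphi(1)\varphi(\theta)}{\varphi(\theta+1)},\qquad0<\theta<b-1 .
\]
By \eqref{gM} and the case $\theta'=\theta+1$ of \eqref{R},
\begin{equation}\label{one}
\varphi(1)e^{-[g(\theta+1)-g(\theta)]}=x(\theta),\qquad
\varphi(1)e^{-[(g-k)(\theta+1)-(g-k)(\theta)]}=1-x(\theta).
\end{equation}

To compute the second moment, let $\sigma=\varphi(2)/\varphi(1)^2>1$. The generating function of pairs of paths with a common endpoint is
\[
\mathcal G(a,a')=\sum_{i,j\ge0}\binom{i+j}i^2a^i(a')^j=\big((1-a-a')^2-4aa'\big)^{-1/2}.
\]
Along every ray in the positive quadrant it increases from $1$ to $\infty$, and it is finite exactly when $\sqrt a+\sqrt{a'}<1$. Pairs that first meet at their endpoint have generating function $1-1/\mathcal G$. Each meeting contributes a factor $\sigma$ to the second moment. Hence
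\[
\sum_{n,y}\E Z_{n,y}^2\,\varphi(1)^{-2n}a^{n-y}(a')^y=\sum_{i\ge0}\sigma^i(1-1/\mathcal G)^i .
\]
The boundary of convergence is $1/\mathcal G=\delta$, where $\delta=1-1/\sigma>0$. In other words,
\begin{equation}\label{two}
(1-a-a')^2-4aa'=\delta^2\quad\text{when}\quad a=\varphi(1)^2e^{-\Lambda(2,\kappa)},\quad a'=\varphi(1)^2e^{\kappa-\Lambda(2,\kappa)} .
\end{equation}

Take $0<\theta<b-2$ and $\kappa=k(\theta+2)-k(\theta)$. Write $x_1=x(\theta)$ and $x_2=x(\theta+1)$. By \eqref{R} and \eqref{one}, $a=x_1x_2$ and $a'=(1-x_1)(1-x_2)$. With these values the left side of \eqref{two} equals $(x_1-x_2)^2$. Log-convexity of $\varphi$ gives $x_1\ge x_2$, so $x_1-x_2=\delta$. With $c=\delta/\varphi(1)$, this reads
\begin{equation}\label{rec}
\frac{\varphi(\theta)}{\varphi(\theta+1)}=c+\frac{\varphi(\theta+1)}{\varphi(\theta+2)} .
\end{equation}

Let $\theta_0<0$ be the left endpoint of the interval on which $\varphi$ is finite. By analyticity, \eqref{rec} holds on $(\theta_0,b-2)$. If $\theta_0$ were finite, \eqref{rec} would continue $\varphi$ analytically across $\theta_0$, contrary to Landau's theorem. So \eqref{rec} holds for all $\theta<b-2$. At the integers it gives
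\[
\E Y^{-j}=\prod_{i=0}^{j-1}\big(\E Y^{-1}+ic\big),\qquad j\ge1 .
\]
These are the moments of the gamma distribution with shape $\E Y^{-1}/c$ and scale $c$, which is determined by its moments.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(c)$\Rightarrow$(b). Multiplying $Y$ by a constant adds the same constant to $H$ and $r$, so we may take the scale to be $1$. By \cite[Theorem 2.1]{GS},
\[
p(v)=\inf_{0<\theta<\mu}\{-\Psi_0(\theta)-v\,u(\theta)\},\qquad u(\theta)=\Psi_0(\mu-\theta)-\Psi_0(\theta).
\]
The function $u(\cdot)$ is a decreasing bijection from $(0,\mu)$ onto $\R$. As a function of $u$, the quantity $-\Psi_0(\theta)$ has slope $\Psi_0'(\theta)/(\Psi_0'(\theta)+\Psi_0'(\mu-\theta))$. This slope lies in $(0,1)$ and increases with $u$. By convex duality, $H(u(\theta))=-\Psi_0(\theta)$. So \eqref{GSf} is \eqref{JV}, with $m$ the image of Lebesgue measure under $u(\cdot)$.

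(b)$\Rightarrow$(a). The function $H$ is not affine on $\R$, since its slope tends to $0$ at $-\infty$ and to $1$ at $+\infty$.

(a)$\Rightarrow$(c). Choose $u_0\in U$ such that $H$ is affine on no neighborhood of $u_0$. Shrink $U$ around $u_0$ so that $m(U)<\infty$ and, by Theorem \ref{reg}, all antishocks in $U$ have $(r,v)\in O$. These points $(r,v)$ form an open set, on which
\[
J(r,v)=\int_U(r+uv-H(u))_+\,m(du).
\]
The one-sided $r$-derivatives of the integral are $m((u_-,u_+))$ and $m([u_-,u_+])$. Since $J$ is differentiable, $m$ has no atom at $u_\pm$. By \eqref{Leg}, the point $(\xi,\kappa)$ with $\nabla\Lambda(\xi,\kappa)=(r,v)$ satisfies
\begin{equation}\label{mom}
\xi=\int_{u_-}^{u_+}dm,\qquad\kappa=\int_{u_-}^{u_+}u\,dm,\qquad\Lambda(\xi,\kappa)=\int_{u_-}^{u_+}H\,dm .
\end{equation}

We claim that $H$ is strictly convex on $U$. If not, let $(a,b)$ be a maximal open subinterval of $U$ on which $H$ is affine. It is not all of $U$, and by symmetry we may assume $b\in U$. For $a<a'<b<b'\in U$, the pair $(a',b')$ is an antishock. Let $b'\downarrow b$ in \eqref{mom}. If $m((a',b])>0$, we obtain a point with $0<\xi\le2$ and $\Lambda(\xi,\kappa)=\xi H(\kappa/\xi)$, contrary to Lemma \ref{strict}. So $m((a,b])=0$. But then, for fixed $b'$, all the antishocks $(a',b')$ have the same $(\xi,\kappa)$ and hence the same chord. This is impossible, since that chord meets $H$ in only two points. The claim follows.

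Thus \eqref{mom} holds for all $u_-<u_+$ in $U$. In particular $m$ has no atoms and gives positive mass to every subinterval. Its distribution function is a homeomorphism from $U$ onto an open interval $I$, with an increasing inverse $\theta\mapsto u(\theta)$. Let $k$ and $g$ be antiderivatives of $u(\theta)$ and $H(u(\theta))$. Then $k$ is convex and \eqref{mom} is \eqref{R}. Proposition \ref{rigid} completes the proof.
\end{proof}

\section{Proofs for the stationary polymer}

\begin{proof}[Proof of Theorem \ref{stat}]
If $Y$ is inverse gamma, the increments of the stationary log-gamma polymer along a down-right path are independent \cite[Theorem 3.3]{Sep}. This gives stationary measures under which the $X_y$ are i.i.d.\ with an exponential moment, so \eqref{add} holds.

Conversely, assume \eqref{add}, with $\e\le1$. The function $k$ is convex and $k(0)=0$. We shall prove that whenever $0=\theta_0<\theta_1<\dots<\theta_l<\e/2$,
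\begin{equation}\label{goal}
\sum_{j=1}^l\Lambda\big(\theta_j-\theta_{j-1},\,k(\theta_j)-k(\theta_{j-1})\big)=\int_0^{\theta_l}H(k'(\theta))\,d\theta .
\end{equation}
Subtracting the case $l=1$ from the case $l=2$ gives \eqref{R} on $(0,\e/2)$, with $g(\theta)=\int_0^\theta H(k')$. The theorem then follows from Proposition \ref{rigid}.

Let $q$ be a large integer and $\delta=\theta_l/q$. Bring the sequence back to $0$ in small steps, by setting $\theta_{l+i}=\theta_l-i\delta$ for $1\le i\le q$. For $1\le j\le l+q$ put
\[
c_j=\theta_j-\theta_{j-1},\qquad\kappa_j=k(\theta_j)-k(\theta_{j-1}),\qquad z_j=2nj .
\]
Thus $c_j>0$ for $j\le l$ and $c_j=-\delta$ for $j>l$. Denote the left side of \eqref{goal} by $\Sigma$. Since $\sum_jc_j=0$, stationarity gives
\begin{equation}\label{Qn}
E_n:=\E\exp\sum_jc_jh(0,z_j)=\E\exp\sum_jc_jh(n,z_j).
\end{equation}
Summation by parts and \eqref{add} show that $0<E_n<\infty$ for large $n$. They also show that, uniformly over $0\le x_j\le n$,
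\begin{equation}\label{shift}
\E\exp\sum_jc_jh(0,z_j-x_j)=E_n\exp\Big(\sum_j\kappa_jx_j+o(n)\Big).
\end{equation}
Iterating \eqref{dyn} gives
\begin{equation}\label{HL}
e^{h(n,z_j)}=\sum_{x=0}^ne^{h(0,z_j-x)}Z^j_x ,
\end{equation}
where $Z^j_x$ has the law of $Z_{n,x}$. The families $(Z^j_x)_x$ for different $j$ use disjoint weights. So they are independent of each other and of $h(0,\cdot)$.

\medskip\emph{Upper bound on the right side of \eqref{Qn}.} For $j\le l$, bound the $c_j$th power of the sum \eqref{HL} by $(n+1)^{c_j}$ times the sum of the $c_j$th powers. For $j>l$ the exponent is negative, and we keep only the term $x=\fl{nv_j}$. Here $v_j$ attains the maximum in \eqref{H} at $u_j=\kappa_j/c_j$. By \eqref{shift}, \eqref{La} and \eqref{conc} with $\xi=-\delta$,
\[
E_n\le E_n\exp\Big(n\Sigma+n\sum_{j>l}\big(-\delta H(u_j)+C\delta^2\big)+o(n)\Big).
\]
Let $n\to\infty$ and then $q\to\infty$. The $u_j$ are difference quotients of the convex function $k$ on a grid of mesh $\delta$. Hence $\Sigma\ge\int_0^{\theta_l}H(k')$.

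\medskip\emph{Lower bound on the right side of \eqref{Qn}.} For $j\le l$, choose $x_j$ to maximize $e^{\kappa_jx}\,\E Z_{n,x}^{c_j}$. Define
\[
V=\prod_{j\le l}\big(e^{h(0,z_j-x_j)}Z^j_{x_j}\big)^{c_j}\prod_{j>l}e^{-\delta h(0,z_j)},\qquad
V'=\prod_{j>l}e^{\delta(h(n,z_j)-h(0,z_j))}.
\]
Then $\exp\sum_jc_jh(n,z_j)\ge V/V'$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
E_n\ge(\E V)^2/\E[VV'] .
\end{equation}
By \eqref{shift}, $\E V=E_ne^{n\Sigma+o(n)}$.

To estimate $\E[VV']$, use \eqref{HL} to bound the $j$th factor of $V'$ by
\[
(n+1)^\delta\sum_{x=0}^ne^{\delta B(z_j-x,z_j)}(Z^j_x)^\delta .
\]
Multiplying $V$ by $e^{\delta B(z_j-x,z_j)}$ raises the tilt on the interval $(z_j-x,z_j)$ from $\theta_{j-1}$ to $\theta_{j-1}+\delta<\e$. Put $\tilde u_j=(k(\theta_{j-1}+\delta)-k(\theta_{j-1}))/\delta$. By \eqref{add} and \eqref{La},
\[
\E[VV']\le\E V\cdot\exp\Big(n\sum_{j>l}\Lambda(\delta,\delta\tilde u_j)+o(n)\Big).
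\]
Insert this in \eqref{CS}, let $n\to\infty$, and use Lemma \ref{basic}(c):
\[
\Sigma\le\sum_{j>l}\big(\delta H(\tilde u_j)+C\delta^2\big).
\]
Letting $q\to\infty$ gives $\Sigma\le\int_0^{\theta_l}H(k')$. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
It suffices to show that each property implies \eqref{add}.

Assume (i), let $|\theta_i|<1/(2C)$, and put $n=y_l-y_0$. The $j$th cumulant of $\sum_i\theta_iB(y_{i-1},y_i)$ is at most $n2^{-j}j!$ in absolute value. So the left side of \eqref{add} is finite and equals its cumulant series. For each fixed $j$, summability shows that the terms with sites in different intervals contribute $o(n)$, uniformly in the $y_i$. Dominated convergence in $j$ gives \eqref{add}, with
\[
k(\theta)=\sum_{j\ge1}\frac{\theta^j}{j!}\sum_{y_2,\dots,y_j}\operatorname{cum}(X_0,X_{y_2},\dots,X_{y_j}).
\]

Assume (ii). For $|\theta|<\e$, the sequence $\log\E e^{\theta B(0,n)}$ is finite and additive up to an error of $\log C$. So it equals $nk(\theta)+O(1)$ for some $k(\theta)$. Applying (ii) at $y_1,\dots,y_{l-1}$ gives \eqref{add} with a bounded error.
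\end{proof}

\end{document}
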